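\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, a4wide, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\Nil}{\mathsf{Nil}}
\newcommand{\SLt}{\widetilde{\mathsf{SL}}_2}

\begin{document}
\title{Collapse and symmetry in expanding vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider expanding vacuum spacetimes which collapse along circles or tori, with scale-invariant bounds on the curvature and its first derivative. When the growth rates lie in an explicit range, we show that the collapsing directions are exact local symmetries. In particular, the standard homogeneous spacetimes with $\Nil$, $\Sol$, $\mathbb{H}^2\times\R$ and $\SLt$ slices are not future stable: generic perturbations cannot keep these bounds together with nearby growth rates.
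\end{abstract}
\maketitle

Each of the six aspherical Thurston geometries gives rise to locally homogeneous solutions of the vacuum Einstein equations which have closed slices and expand forever. The hyperbolic one is the Milne spacetime, whose future stability was proved by Andersson and Moncrief \cite{AM}. In the other five cases the slices collapse once they are rescaled by proper time, and it is a basic problem to decide whether these asymptotics survive perturbations without symmetry. The problem is tied to Anderson's theorem \cite{And1} that the Einstein flow produces a weak geometrization of the slices under the assumption
\begin{equation}\label{anderson}
|\Rm|+t|\nabla\Rm|\leq Ct^{-2}.
\end{equation}
In \cite{And2} he asks whether scale-invariant curvature decay persists for small perturbations of homogeneous data.

In this paper we show that, in the presence of \eqref{anderson}, the collapsing asymptotics can only be followed by symmetric solutions. Throughout, $M$ is either a principal circle bundle over a closed oriented surface of positive genus, or an orientable torus bundle over the circle with Anosov monodromy. All five geometries occur among these manifolds. A \emph{future end} of a vacuum spacetime is a region $M\times[1,\infty)$, foliated by Cauchy surfaces, on which
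\[
g=-N^2dt^2+h_t .
\]
We consider ends of \emph{bounded geometry}, and we record their growth by \emph{exponents} $(\sigma,m,q,\delta)$. Roughly, no direction expands faster than $t^\sigma$, the volume is $O(t^m)$, the fibers have size $O(t^q)$, and $\delta$ bounds the spatial rate at which torus fibers change shape (the precise definitions are in Section \ref{ends}). Our main result is the following.

\begin{thm}\label{main}
Consider the vacuum initial data on $M$ with non-zero constant mean curvature, with the $C^\infty$ topology. For an open and dense set of such data, the maximal globally hyperbolic development has no future end of bounded geometry which satisfies \eqref{anderson} and has exponents with
\begin{equation}\label{range}
q+2\delta<1,\qquad 3\sigma+m+2q+4\delta<6.
\end{equation}
\end{thm}

Call a homogeneous solution \emph{future stable} if, for every $\eta>0$, all constant mean curvature data close enough to those of a given homogeneous slice develop a future end of bounded geometry which satisfies \eqref{anderson}, and whose exponents exceed those of the homogeneous solution by at most $\eta$. No convergence is required, and the foliation may be chosen freely. The standard models are recalled in Examples \ref{kasner}--\ref{nut}. Their exponents satisfy the open conditions \eqref{range}, so we obtain the following.

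\begin{cor}\label{unstable}
The following spacetimes are not future stable: the non-flat Kasner solutions on $T^3$, Taub's solutions on $\Nil$-manifolds, the Ellis--MacCallum solution on $\Sol$-manifolds, and the locally rotationally symmetric solutions on $\mathbb{H}^2\times\R$- and $\SLt$-manifolds.
\end{cor}

Within the class of $U(1)$-symmetric solutions over a surface of higher genus, small data global existence was proved by Choquet-Bruhat and Moncrief \cite{CBM}, \cite{CB}. Our result shows that the symmetry cannot be dropped while keeping such asymptotics. Linear perturbations of the $\mathbb{H}^2\times\R$ and $\Nil$ models were studied in \cite{TMY} and \cite{Tan}. The closest nonlinear results are due to Ringstr\"om, and concern solutions with local symmetries. He showed that the general homogeneous $\SLt$ solution violates \eqref{anderson} \cite{Rin1}, and that homogeneous solutions on $T^3$ are unstable among $T^2$-symmetric ones \cite{Rin2}. Without symmetry, Anderson \cite{And1} and Lott \cite{Lott} showed that the rescaling \emph{limits} of collapsing solutions have continuous symmetries. We prove instead that the spacetime itself is symmetric.

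\begin{thm}\label{rigid}
Consider a future end of bounded geometry with exponents $(\sigma,m,q,\delta)$. Suppose that, for some $k\geq1$ and $0<\alpha\leq1$,
\[
|\nabla^j\Rm|=O(t^{-2-j\alpha})\quad\text{for }0\leq j\leq k,
\]
and that
\begin{equation}\label{gap}
\alpha>q+2\delta,\qquad 3\sigma+m-4<2k(\alpha-q-2\delta).
\end{equation}
If $M$ is a circle bundle, then $S^1$ acts non-trivially by isometries on an open set containing all late slices. If $M$ is a torus bundle, the same holds on the infinite cyclic cover for an action of $T^2$ normalized by the deck transformations.
\end{thm}

Assumption \eqref{anderson} is the case $k=\alpha=1$, in which \eqref{gap} becomes \eqref{range}. We do need some decay of $\nabla \Rm$, although near the $\Sol$ model very little is enough (Remark \ref{weak}). We make no claim under a bound on $\Rm$ alone, and we do not determine what the non-symmetric solutions eventually look like.

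In Section \ref{ends}, we give the definitions and discuss the models. In Section \ref{flow}, we attach to a short loop a canonical circle action, whose failure to be isometric is bounded by a small multiple of the derivative $w$ of the curvature along the orbits. This $w$ has no zero Fourier mode along the fibers, so it consists of gravitational waves of very high frequency. In Section \ref{energy}, we show that such waves cannot lose energy as quickly as the hypotheses demand, which proves Theorem \ref{rigid}. Theorem \ref{main} is deduced in Section \ref{generic}.

\vspace{0.3cm}
\section{Future ends and their homogeneous models}\label{ends}

Consider a future end. We denote by $n$ the future unit normal of the slices, and by $D$ the gradient within a slice. The second fundamental form $K$ is defined by $\partial_th_t=2NK$, and $\lambda$ is its largest eigenvalue. Norms are taken with respect to the Riemannian metric $\hat g=N^2dt^2+h_t$. We say that the end has \emph{bounded geometry} if
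\[
C^{-1}\leq N\leq C,\qquad t|dN|+t|\nabla n|+t^2|\nabla^2n|+t^2|\Rm|\leq C,\qquad \mathrm{inj}(\tilde M,h_t)\geq t/C,
\]
where $\tilde M$ is the universal cover.

Let $\Lambda\subset\pi_1(M)$ be the fundamental group of the fiber, so that $\Lambda$ is $\Z$ or $\Z^2$. For a circle bundle, put $\hat M=M$ and $z=0$. For a torus bundle, let $\hat M$ be the infinite cyclic cover, and let $\mu$ generate its deck group. In this case $z$ denotes a smooth function on $\hat M\times[1,\infty)$ with $z\circ\mu=z+z_0$ for a constant $z_0>0$. In both cases $\Lambda$ is central in $\pi_1(\hat M)$. For $\gamma\in\Lambda$ and $x\in\tilde M$, write $\ell_\gamma(x,t)=d_{h_t}(x,\gamma x)$.

The end has \emph{exponents} $(\sigma,m,q,\delta)$ if, for some such $z$, all $\gamma\in\Lambda$ and all large $t$,
\begin{equation}\label{exponents}
N\lambda+|DN|\leq\frac{\sigma}{t},\qquad \mathrm{vol}(M,h_t)\leq Ct^m,\qquad \ell_\gamma\leq C_\gamma t^qe^{|z|},\qquad N|dz|\leq\frac{\delta}{t}.
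\end{equation}
For a circle bundle we can take $\delta=0$.

The following solutions are classical, see \cite{WE}. In each of them $t$ is proper time, so $N=1$. The rescaled solutions converge smoothly on the universal cover to a Kasner or flat spacetime, and both bounded geometry and \eqref{anderson} hold. We list the limiting exponents: \eqref{exponents} holds for any strictly larger ones.

\begin{example}\label{kasner}
The Kasner metrics on $T^3$ are $-dt^2+\sum t^{2p_i}dx_i^2$, where $\sum p_i=\sum p_i^2=1$. They are non-flat exactly when $p=\max p_i<1$, and have exponents $(p,1,p,0)$. Taub's solutions on $\Nil$-manifolds (Bianchi type II) are asymptotic to non-flat Kasner solutions, and have exponents of the same form. The second expression in \eqref{range} equals $5p+1<6$.
\end{example}

\begin{example}\label{sol}
The Ellis--MacCallum metric (Bianchi type $\mathrm{VI}_0$)
\[
r^{-1/2}e^{r^2}(-dr^2+dz^2)+r(e^{2z}dx^2+e^{-2z}dy^2)
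\]
descends to every Anosov torus bundle. Here $t\sim r^{-5/4}e^{r^2/2}$, so $r^2\sim2\log t$ and $|\partial_z|\sim rt$. Hence $t\lambda\to1$, $t|dz|\to0$, the volume is $O(t\log t)$, and $\ell_\gamma=O(r^{1/2}e^{|z|})$. The exponents are $(1,1,0,0)$, and the second expression in \eqref{range} equals $4$.
\end{example}

\begin{example}\label{nut}
Let $(\Sigma,g_\Sigma)$ be a closed hyperbolic surface. Let $\vartheta$ be a multiple of a connection form on a circle bundle over it, with $d\vartheta=2l\,\mathrm{vol}_\Sigma$. For large $r$, consider
\[
-F^{-1}dr^2+F\vartheta^2+(r^2+l^2)g_\Sigma,\qquad F=\frac{r^2+2cr-l^2}{r^2+l^2}.
\]
These are the locally rotationally symmetric solutions with geometry $\mathbb{H}^2\times\R$ (Bianchi type III, $l=0$) and $\SLt$ (Bianchi type VIII, $l\neq0$). As $t\sim r$ and $F\to1$, the exponents are $(1,2,0,0)$, and the second expression in \eqref{range} equals $5$.
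\end{example}

Local estimates near a point $p=(x,t_0)$ of $\tilde M\times[2,\infty)$ will be made \emph{in the units of $p$}, that is, for the metric $t_0^{-2}g$ and the time $t/t_0$. In these units the slice through $p$ has bounded curvature, by the Gauss equation, and injectivity radius bounded below. It therefore has harmonic coordinates, with uniform $C^1$ bounds, on a ball of fixed radius around $x$. Extend them so that they are constant along $\partial_t$. As $N$ and $K$ are bounded in $C^1$, we obtain a spacetime chart of fixed size in which $\hat g$ is uniformly Euclidean and has bounded first derivatives. The Gram--Schmidt process then gives an orthonormal frame starting with $n$, which is bounded in $C^1$ and has bounded connection coefficients. We call these the \emph{uniform} charts and frames.

\vspace{0.3cm}
\section{The flow of a short loop}\label{flow}

Collapse with bounded curvature always produces approximate symmetries \cite{CFG}. We need one whose error is controlled \emph{linearly} by the variation of the curvature along its orbits. We construct it from the canonical parallelism of the frame bundle, which was used in the study of collapse by Ghanaat, Min-Oo and Ruh \cite{GMR}.

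Let $P$ be the bundle of oriented and time-oriented orthonormal frames of $\tilde M\times(1,\infty)$. A frame is \emph{adapted} if its first vector is $n$. The solder form and the Levi-Civita connection together give a parallelism
\[
\omega:TP\to\mathfrak p=\R^{1,3}\oplus\mathfrak{so}(1,3).
\]
The structure equations read
\[
d\omega(\xi,\xi')=\kappa(\omega(\xi),\omega(\xi')),\qquad\kappa=\kappa_0+R.
\]
Here $\kappa_0$ is a constant bilinear map, and the function $R$ on $P$ lists the components of the curvature. In vacuum, $R$ takes values in the space of algebraic Weyl tensors. For $v\in\mathfrak p$, let $\Phi^v_\tau$ be the flow of the vector field $\omega^{-1}(v)$. Isometries of the spacetime preserve $\omega$, so they commute with these flows.

Fix an $SO(3)$-invariant Euclidean norm on $\mathfrak p$, and measure lengths in $P$ by $|\omega|$. In the units of its base point, an adapted frame is the center of a compact ball of fixed radius on which $\kappa$ is bounded. The uniform charts and frames identify this ball, in a uniformly bi-Lipschitz way, with a subset of $\R^4\times SO(1,3)$.

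\begin{lemma}\label{log}
There are constants $r_1,d_0,C>0$ with the following property. Let $u$ be an adapted frame at $p=(x,t)$, where $t\geq 2$. Suppose that $\ell_\gamma\leq d\cdot t$ on the $h_t$-ball of radius $t$ around $x$, with $d\leq d_0$. Then, in the units of $p$, the equation
\begin{equation}\label{logeq}
\Phi^v_1(u)=\gamma u
\end{equation}
has exactly one solution with $|v|\leq r_1$. It satisfies $|v|\leq Cd$, and it is a regular point of $v\mapsto\Phi^v_1(u)$.
\end{lemma}

\begin{proof}
Vary $v$ in the direction $v'$, and let $Y(\tau)$ be the value of $\omega$ on the resulting variation of $\Phi^v_\tau(u)$. The structure equations give $Y'=v'+\kappa(v,Y)$ and $Y(0)=0$, so $Y(1)=v'+O(|v||v'|)$. Thus, on a ball of fixed radius, $v\mapsto\Phi_1^v(u)$ is a local diffeomorphism which changes lengths by a factor between $1/2$ and $2$. Short paths, and homotopies through short paths, can therefore be lifted. A short loop near $u$ contracts through loops of comparable length, so the map is injective on a ball of some fixed radius $r_1$.

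It remains to join $u$ to $\gamma u$ by a path of length $O(d)$. Let $\Pi$ be parallel transport in the slice along the shortest geodesic from $x$ to $\gamma x$. Let $\xi$ be tangent to the slice at $x$, of small fixed length. The point $\exp_x\xi$ is within $O(d)$ of $\exp_{\gamma x}\Pi\xi$, by the curvature bound. It is also within $d$ of $\gamma\exp_x\xi=\exp_{\gamma x}d\gamma(\xi)$. Hence $d\gamma=\Pi+O(d)$. We can now transport the spatial part of $u$ along the geodesic, and then rotate it to $\gamma u$. As $K$ is bounded, this path has length $O(d)$.
\end{proof}

From now until the end of Section \ref{energy} we assume the hypotheses of Theorem \ref{rigid}, and we fix $\gamma\in\Lambda\setminus\{1\}$. By \eqref{gap}, we can choose $a>3\sigma$ and $b>2\delta$ so that
\begin{equation}\label{choice}
\nu=\alpha-q-b>0,\qquad a+m-4<2k\nu.
\end{equation}
For a large time $t_1$, put
\[
y=b\log(t/t_1)-\sqrt{1+z^2},\qquad\varepsilon=t^{-\nu}.
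\]
All constants below are independent of $t_1$.

On $\{y>-1\}$ we have $t>t_1$ and $e^{|z|}\leq Ct^b$. By \eqref{exponents}, Lemma \ref{log} applies there with $d=Ct^{q+b-1}$. It defines a function $v$ on adapted frames with
\begin{equation}\label{vsmall}
|v|\leq Ct^{\alpha-1}\varepsilon\leq C\varepsilon
\end{equation}
in the units of the base point. By uniqueness and the implicit function theorem, $v$ is smooth, $SO(3)$-equivariant and $\pi_1(\hat M)$-invariant. We extend it to all frames by $v(uA)=\mathrm{Ad}(A^{-1})v(u)$, so that it remains a regular solution of \eqref{logeq}. Define
\[
X=X_\gamma=\omega^{-1}(v).
\]
This vector field does not depend on the units or on $t_1$. It is invariant under the structure group and under $\pi_1(\hat M)$, so it descends to the region $\{y>-1\}$ of $\hat M\times(1,\infty)$.

The function $v$ is constant along the flow $\varphi_\tau$ of $X$. Indeed, let $u$ lie over $\{y>-1/2\}$, and put $v_0=v(u)$ and $u_\tau=\Phi^{v_0}_\tau(u)$. By \eqref{vsmall}, this curve stays over $\{y>-1\}$ for $0\leq \tau\leq1$, and
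\[
\Phi_1^{v_0}(u_\tau)=\Phi^{v_0}_\tau(\gamma u)=\gamma u_\tau .
\]
Regular solutions of \eqref{logeq} are locally unique, so the set of $\tau$ with $v(u_\tau)=v_0$ is open and closed. We conclude that
\[
\varphi_\tau(u)=\Phi^{v(u)}_\tau(u),\qquad\varphi_1=\gamma.
\]
Let $\Omega\subset\hat M\times(1,\infty)$ be the union of the orbits that meet $\{y>-1/2\}$. On $\Omega$ the flow is a non-trivial circle action.

The function
\[
w=X(R)
\]
is equivariant, so it defines a tensor field on $\Omega$ with the symmetries of a Weyl tensor. We write $(\Div w)_{bcd}=\nabla^aw_{abcd}$ and $\langle w\rangle(u)=\int_0^1|w(\varphi_\tau u)|\,d\tau$. The key estimates are the following.

\begin{prop}\label{key}
Let $u$ be an adapted frame over $\Omega$. In the units of its base point, we have at $u$:
\begin{enumerate}
\item $|\varphi_\tau^*\omega-\omega|\leq C\varepsilon$ for $0\leq\tau\leq1$;
\item $|\mathcal L_X\omega|\leq C|v|\langle w\rangle$;
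\item $\int_0^1w(\varphi_\tau u)\,d\tau=0$ and $|w|\leq C\varepsilon^k$;
\item $|\Div w|\leq C\varepsilon\langle w\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\xi\in T_uP$, and put $Y(\tau)=\omega(d\varphi_\tau\xi)$ and $\kappa_\tau=\kappa(\varphi_\tau u)$. Cartan's formula gives $\mathcal L_X\omega=dv+\kappa(v,\omega)$. As $v$ is invariant under the flow, this means
\[
Y'(\tau)=dv(\xi)+\kappa_\tau(v,Y(\tau)).
\]
The first term does not depend on $\tau$. Moreover $Y(1)=Y(0)$, because $\varphi_1=\gamma$ preserves $\omega$. So $Y'$ has mean zero on $[0,1]$, and it is bounded by its oscillation:
\[
\sup|Y'|\leq\osc Y'\leq|v|\big(\osc\kappa\cdot\sup|Y|+\sup|\kappa|\cdot\sup|Y'|\big).
\]
Since $\sup|Y|\leq|Y(0)|+\sup|Y'|$ and $|v|$ is small, we obtain
\[
\sup|Y'|\leq C|v|\osc\kappa\cdot|Y(0)|.
\]
Now $\osc\kappa\leq C$ gives (1), and $\osc\kappa=\osc R\leq C\langle w\rangle$ gives (2).

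The function $\tau\mapsto R(\Phi^v_\tau u)$ has period $1$, and its derivative is $w$. All of its derivatives have mean zero, so the supremum of each is bounded by that of the next. Its $k$th derivative is a sum of terms of degree $k$ in $v$, each linear in some $\nabla^j\Rm$ with $j\leq k$. In our units $|\nabla^j\Rm|\leq Ct^{j(1-\alpha)}$, where $t$ is the original time of the base point. Hence (3) follows from \eqref{vsmall}.

Finally, let $E_0,\dots,E_3$ be the standard horizontal vector fields on $P$. The vacuum Bianchi identity is $E^a(R_{abcd})=0$. Applying $X$, we find
\[
(\Div w)_{bcd}=E^a(XR_{abcd})=[E^a,X](R_{abcd}).
\]
As $\omega(E_a)$ is constant, $\omega([E_a,X])=(\mathcal L_X\omega)(E_a)$. Since $|dR|\leq Ct^{1-\alpha}$, (4) follows from (2) and \eqref{vsmall}.
\end{proof}

In the frame $\varphi_\tau u$, the components of $n$ differ by $O(\varepsilon)$ from those in $u$. Together with (1), this shows that on $\Omega$ the map $\varphi_\tau$ preserves $\hat g$, $n$, $t$ and the volume form up to relative errors $O(\varepsilon)$. Let us average $y$ over the action:
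\[
\bar y=\int_0^1y\circ\varphi_\tau\,d\tau.
\]
This is an invariant function on $\Omega$, with $\bar y=y+O(\varepsilon)$ and $|d\bar y|\leq C/t$. By \eqref{exponents}, we have $n(y)-|Dy|\geq(b-2\delta)/(Nt)$. So there is $c_1>0$ such that, for $t_1$ large,
\begin{equation}\label{timelike}
n(\bar y)-|D\bar y|\geq c_1/t.
\end{equation}

\vspace{0.3cm}
\section{The energy of the non-zero modes}\label{energy}

The goal of this section is the following vanishing result.

\begin{prop}\label{vanish}
If $t_1$ is large enough, then $w=0$ on $\{\bar y>0\}$. In this region $\mathcal L_X\omega=0$, so $X$ is a Killing field.
\end{prop}

We use the Bel--Robinson tensor of $w$,
\[
Q_{abcd}=w_{aecf}\,w_b{}^e{}_d{}^f+{*w}_{aecf}\,{*w}_b{}^e{}_d{}^f .
\]
Its standard properties are as follows (see Chapter 7 of \cite{CK}). It is totally symmetric and trace-free, and $|\Div Q|\leq C|w||\Div w|$. The density $\rho=Q(n,n,n,n)$ is comparable to $|w|^2$. The vector field $J$ dual to $-Q(\cdot,n,n,n)$ is future causal, with normal component $\rho$. We denote by $\Theta$ the restriction of $Q(\cdot,\cdot,n,n)$ to the slices, so that $\operatorname{tr}\Theta=\rho$.

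All integrals below are with respect to the spacetime volume. In the original units, Proposition \ref{key} gives $\rho\leq Ct^{-4-2k\nu}$. The slice of $\Omega$ at time $t$ has volume $O(t^m\log t)$. Therefore \eqref{choice} implies
\begin{equation}\label{finite}
\int_\Omega t^{a-1}\rho<\infty.
\end{equation}

The stress $\Theta$ is not pointwise non-negative. We show that it is almost non-negative on average, in line with the principle that high-frequency gravitational waves behave like a gas of massless particles \cite{Bur}. The tool is compensated compactness with variable coefficients \cite{Ger}, \cite{Tar}, in the following form.

\smallskip
\emph{Let $U\subset\R^4$ be open, let $A^\beta$ be continuous real matrix functions on $U$, and let $B$ be a continuous, compactly supported family of real quadratic forms. Assume that $B_x\geq0$ on the kernel of $A^\beta(x)\xi_\beta$, for all $x$ and all real $\xi\neq0$. If $w_j\to0$ weakly in $L^2(U)$ and $\partial_\beta(A^\beta w_j)\to0$ in $H^{-1}_{\mathrm{loc}}(U)$, then $\liminf\int B(w_j)\geq0$.}

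\begin{lemma}\label{positive}
Given $L,\eta>0$, the following holds for $t_1$ large enough. Let $S$ be a non-negative, locally Lipschitz, symmetric $2$-tensor tangent to the slices. Suppose that it is supported in $\{\bar y\geq2\}$ and that $|S|+t|\nabla S|\leq Lt^{a-1}$. Then
\[
\int\langle\Theta,S\rangle\geq-\eta\int_{\{\bar y\geq1\}}t^{a-1}\rho .
\]
\end{lemma}

\begin{proof}
For $p$ in the universal cover, let $B(p,r)$ be the $\hat g$-ball of radius $r$ in the units of $p$. Fix $r$ so small that, whenever $\bar y(p)\geq1$, the ball $B(p,3r)$ lies in a uniform chart and $\bar y$ varies by less than $1/2$ on it.

We first prove a local statement. Given $\eta'>0$, if $t_1$ is large, $\bar y(p)\geq3/2$, and $S\geq0$ is supported in $B(p,r)$ with Lipschitz norm at most $1$ in the units of $p$, then
\begin{equation}\label{local}
\int\langle\Theta,S\rangle\geq-\eta'\int_{B(p,2r)}\rho.
\end{equation}
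Suppose not, and take counterexamples $p_j$, $S_j$ with $t(p_j)\to\infty$. Let $w_j$ be the vector of components of $w$ in the uniform frame at $p_j$, normalized to have unit $L^2$ norm on $B(p_j,2r)$. After passing to a subsequence, the metrics, the frames and the tensors $S_j$ converge uniformly in the charts. We may then fix a coordinate domain $U$ with $B(p_j,5r/4)\subset U\subset B(p_j,3r/2)$. For large $j$, the orbit segments $\varphi_\tau(U)$, $|\tau|\leq1$, lie in $B(p_j,2r)$.

The flow carries the uniform frame to itself up to a Lorentz transformation $1+O(\varepsilon)$. So Proposition \ref{key}(3) shows that $\int_0^1w_j\circ\varphi_\tau\,d\tau$ is $O(\varepsilon)$ in $L^2(U)$. On the other hand, for a test function $\psi$ on $U$, a change of variables gives
\[
\int\psi\,(w_j\circ\varphi_\tau)=\int\psi\,w_j+O(\varepsilon).
\]
Hence $w_j\to0$ weakly in $L^2(U)$.

Let $A_j^\beta\partial_\beta$ be the principal part of $\Div$ in the chart. By Proposition \ref{key}(4) and the bounds on the frames, $\partial_\beta(A_j^\beta w_j)$ is bounded in $L^2(U)$. It tends to zero weakly, and thus strongly in $H^{-1}_{\mathrm{loc}}$. The same is then true of $\partial_\beta(A^\beta w_j)$, where $A^\beta$ is the uniform limit of $A_j^\beta$.

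The kernel of $A^\beta\xi_\beta$ consists of the Weyl tensors with $\xi^aw_{abcd}=0$. In terms of the Weyl spinor, this reads $\xi^{AA'}\Psi_{ABCD}=0$. A non-zero solution exists only if $\xi=\pm o\bar o$ is null, and then $\Psi$ is a multiple of $o^4$. Since $Q$ is a positive multiple of $\Psi\bar\Psi$, it is a non-negative multiple of $\xi^{\otimes4}$. So $\Theta\geq0$ on the kernel. Compensated compactness now gives $\liminf\int\langle\Theta(w_j),S_j\rangle\geq0$, a contradiction. This proves \eqref{local}.

To globalize, we use a continuous partition of unity on the universal cover. Let $\psi_p$ be a fixed bump function of the rescaled distance from $p$, supported in $B(p,r)$, and divide it by its integral over $p$, so that
\[
\int\psi_p(x)\,t(p)^{-4}\,dp=1\quad\text{for all }x.
\]
The universal cover is not collapsed, so the normalizing factor is bounded above and below. The functions $\psi_p$ are therefore uniformly Lipschitz in the units of $p$, and $\psi_p(x)$ is invariant under the diagonal action of the deck group. If $\psi_pS\neq0$, then $\bar y(p)\geq3/2$ and $B(p,2r)\subset\{\bar y\geq1\}$. In the original units, \eqref{local} gives
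\[
\int\psi_p\langle\Theta,S\rangle\geq-CL\eta'\int_{B(p,2r)}t^{a-1}\rho .
\]
Integrate this against $t(p)^{-4}dp$ over those $p$ in a fundamental domain of $\pi_1(\hat M)$ for which $\psi_pS\neq0$. By invariance, we may instead let $p$ range over the cover and $x$ over a fundamental domain; all integrals converge by \eqref{finite}. The left side becomes $\int\langle\Theta,S\rangle$. For each $x$, the set of $p$ with $x\in B(p,2r)$ has bounded measure for $t(p)^{-4}dp$. The lemma follows by taking $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Write $K=\lambda h_t-S_0$. Then $S_0\geq0$, and $|S_0|+t|\nabla S_0|\leq C/t$ by bounded geometry. We have $\nabla_an_b=K_{ab}-n_aD_b\log N$. Using $\operatorname{tr}\Theta=\rho$, the causality of $J$ and \eqref{exponents}, we get
\begin{align*}
\Div J&\geq-3\langle\Theta,K\rangle-3|D\log N|\rho-C|w||\Div w|\\
&\geq-\frac{3\sigma}{Nt}\rho+3\langle\Theta,S_0\rangle-C|w||\Div w|.
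\end{align*}

Choose $A>0$ with $3t|\langle\Theta,S_0\rangle|\leq Ac_1\rho$, where $c_1$ is as in \eqref{timelike}. Let $f$ be a smooth non-decreasing function which vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, is constant on $[4,\infty)$, and satisfies $f'\geq Af$ on $(0,3]$. For instance, $f(s)=e^{As-1/s}$ works on $(0,3]$. Let $\zeta$ be a smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. We evaluate both at $\bar y$, and extend them by zero outside $\Omega$.

We have $J(t^a)=at^{a-1}\rho/N$, and $J(\bar y)\geq c_1\rho/t$ by \eqref{timelike}. So, with $c_0=(a-3\sigma)/\sup N>0$,
\[
\Div(t^afJ)\geq t^{a-1}(c_0f+c_1f')\rho+3t^af\langle\Theta,S_0\rangle-Ct^af|w||\Div w|.
\]
By the choice of $A$, the term containing $f'$ dominates $3t^af(1-\zeta)|\langle\Theta,S_0\rangle|$. Therefore
\begin{equation}\label{pointwise}
\Div(t^afJ)\geq c_0t^{a-1}f\rho+3\langle\Theta,t^af\zeta S_0\rangle-Ct^af|w||\Div w|.
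\end{equation}

The support of $f$ is compact in each bounded time interval. Multiply \eqref{pointwise} by a cutoff $\chi(t/T)$, integrate, and let $T\to\infty$. After integration by parts, the left side is bounded by $C\int_{\Omega\cap\{t\geq T\}}t^{a-1}\rho$, which tends to zero by \eqref{finite}.

Put $I=\int t^{a-1}f\rho$. Lemma \ref{positive} applies to $S=t^af\zeta S_0$, with $L$ independent of $t_1$. So the second term on the right of \eqref{pointwise} has integral at least $-3\eta I/f(1)$. For the third term, Proposition \ref{key}(4) gives
\[
\int t^af|w||\Div w|\leq Ct_1^{-\nu}\int_0^1\!\!\int t^{a-1}f\,|w|\,(|w|\circ\varphi_\tau)\,d\tau\leq Ct_1^{-\nu}I.
\]
Here we used the Cauchy--Schwarz inequality, the exact invariance of $f(\bar y)$, and the approximate invariance of $t$ and of the volume form. Altogether,
\[
0\geq\big(c_0-3\eta/f(1)-Ct_1^{-\nu}\big)\,I .
\]
Choosing first $\eta$ small and then $t_1$ large, we conclude that $I=0$. Thus $w$ vanishes on the invariant set $\{\bar y>0\}$, and so does $\mathcal L_X\omega$ by Proposition \ref{key}(2). In particular the flow preserves the solder form, so it projects to a flow of isometries.
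\end{proof}

We can now assemble the symmetry group.

\begin{proof}[Proof of Theorem \ref{rigid}]
For a circle bundle, $\{\bar y>0\}$ contains all late slices, and we are done.

For a torus bundle, Proposition \ref{vanish} shows that any finite set of fields $X_\gamma$ preserves $\omega$ over $\{|z|<3z_0,\ t>T\}$, for some $T$. The flow of $X_{\gamma'}$ preserves $\omega$ and commutes with $\gamma$, so it preserves equation \eqref{logeq} for $\gamma$. By local uniqueness, it preserves $\omega(X_\gamma)$. Hence $X_\gamma$ and $X_{\gamma'}$ commute, and $\omega(X_\gamma+X_{\gamma'})$ is constant along the flow of their sum. This flow reaches $\gamma\gamma'$ at time $1$. The uniqueness in Lemma \ref{log} then gives
\[
X_{\gamma\gamma'}=X_\gamma+X_{\gamma'}
\]
at late times over $\{|z|<2z_0\}$. It also gives $\mu_*X_\gamma=X_{\mu_*\gamma}$, where $\mu_*$ acts on $\Lambda$ by the monodromy.

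Starting from a basis of $\Lambda$, we obtain a linear map from $\Lambda\otimes\R$ to commuting Killing fields on $V=\{|z|<z_0,\ t>T\}$. For large $T$, it is $\mu$-equivariant on the overlaps of $V$ with $\mu^{\pm1}V$. So it extends equivariantly to $\hat M\times(T,\infty)$. The flows of elements of $\Lambda$ have period $1$, and the orbits have diameter $o(t)$; it is enough to check this over $V$. We obtain the required action of $(\Lambda\otimes\R)/\Lambda$ on the union of the orbits that meet $\{t>2T\}$.
\end{proof}

\begin{remark}\label{weak}
Two other cases of Theorem \ref{rigid} are worth recording. If the exponents exceed those of the $\Sol$ model by at most $\eta<1/5$, the conclusion holds as soon as $|\nabla\Rm|=O(t^{-2-\alpha})$ for some $\alpha>5\eta$. At the other extreme, suppose that $M$ is a circle bundle and that $|\nabla^j\Rm|=O(t^{-2-j})$ for all $j$. Bounded geometry gives finite values of $\sigma$ and $m$, and we can take $k$ large. So the end is $U(1)$-symmetric whenever its fibers have length $O(t^q)$ for some $q<1$, with no assumption of closeness to a model.
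\end{remark}

\vspace{0.3cm}
\section{Genericity}\label{generic}

It remains to carry the symmetry back to the initial surface. For torus bundles this takes a short argument, because the Killing fields only exist on a non-compact cover.

\begin{lemma}\label{slice}
Let $M$ be a torus bundle, and let $(h,K)$ be vacuum data on $M$ of constant mean curvature $H\neq0$. Suppose that their development has a future end as in Theorem \ref{rigid}. Then the lift of $h$ to $\hat M$ has a non-zero Killing field.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the maximal globally hyperbolic development of the lifted data, with initial surface $\Sigma_0$. It contains the cover of the original development, and the late slices are Cauchy surfaces of $\mathcal E$. An element of $T^2$ moves points by $o(t)$ and almost preserves $n$ and $\hat g$, uniformly on $\hat M$ by equivariance. So it maps a late slice to the spacelike graph of a bounded function on $\hat M$, which is again a Cauchy surface. By uniqueness of maximal developments \cite{CBG}, the action extends to $\mathcal E$. The deck transformation $\mu$ also acts on $\mathcal E$; it preserves $\Sigma_0$ and normalizes $T^2$.

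We adapt the usual uniqueness argument for compact slices of constant mean curvature \cite{MT}. The Lorentzian distance from $\Sigma_0$ to a point of $\mathcal E$ is a continuous $\mu$-invariant function, and $T^2\cdot\Sigma_0$ is compact modulo $\mu$. So the distance attains a maximum $s_0$ on this set, at a point of some $\phi(\Sigma_0)$.

Suppose that $s_0>0$. Then there is a timelike geodesic of length $s_0$ which is longest among the curves from $\Sigma_0$ to $\phi(\Sigma_0)$. Both hypersurfaces have mean curvature $H$. Vary the geodesic by the fields $(1+cs)e_i$, where $s$ is proper time and $e_1,e_2,e_3$ is a parallel orthonormal normal frame. As the Ricci tensor vanishes, the three second variations of length add up to
\[
H\big((1+cs_0)^2-1\big)-3c^2s_0 .
\]
This is positive for small $c$ with the sign of $H$, a contradiction.

Thus no $\phi(\Sigma_0)$ enters the timelike future of $\Sigma_0$. Applying this to $\phi^{-1}$ as well, we get $\phi(\Sigma_0)=\Sigma_0$. So $T^2$ acts by isometries on $\Sigma_0$, and the action is non-trivial because it determines the action on $\mathcal E$.
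\end{proof}

We use two results of Beig, Chru\'sciel and Schoen. First, among the constant mean curvature vacuum data on a closed three-manifold, those whose development has no non-zero Killing field form an open and dense set \cite[Theorem 1.3]{BCS}. Second, any metric on a three-manifold has arbitrarily small smooth perturbations with no non-zero conformal Killing field near a given point \cite[Theorem 2.1]{BCS}.

\begin{proof}[Proof of Theorem \ref{main}]
A future end as in the statement satisfies the hypotheses of Theorem \ref{rigid} with $k=\alpha=1$.

Let $M$ be a circle bundle. Then such an end carries a non-zero Killing field near a Cauchy surface. In vacuum, this field extends to the whole globally hyperbolic development \cite{Mon}. The first result of \cite{BCS} completes this case.

Let $M$ be a torus bundle, and let $\mathcal U$ be the set of data whose metric has no non-zero Killing field on $\hat M$. By Lemma \ref{slice}, it suffices to show that $\mathcal U$ is open and dense. A Killing field is determined by its $1$-jet at a point, through a linear ODE along curves. Normalizing this jet, we see that the complement of $\mathcal U$ is closed.

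For density we use the conformal method. No metric on $M$ has a non-zero conformal Killing field. Indeed, the conformal group is compact \cite{Fer}, and a non-trivial circle action on the aspherical manifold $M$ would give $\pi_1(M)$ a non-trivial center \cite{CR}, which is impossible for Anosov monodromy.

Given data $(h,K)$, let $K^\circ$ be the trace-free part of $K$. As there are no conformal Killing fields, the transverse trace-free part $K'$ of $K^\circ$ with respect to a nearby metric $h'$ depends continuously on $h'$, and it equals $K^\circ$ when $h'=h$. Consider the Lichnerowicz equation
\[
-8\Delta_{h'}\phi+\mathrm{scal}_{h'}\,\phi-|K'|^2\phi^{-7}+\tfrac23H^2\phi^5=0 .
\]
For $h'=h$ it has the solution $\phi=1$. By the Hamiltonian constraint, the linearization there is $8(-\Delta_h+|K|^2)$, which is invertible because $H\neq0$. So for $h'$ near $h$ we obtain vacuum data
\[
\big(\phi^4h',\ \phi^{-2}K'+\tfrac13H\phi^4h'\big)
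\]
of mean curvature $H$, which tend to $(h,K)$ as $h'\to h$. By the second result of \cite{BCS}, we can choose $h'$ with no non-zero conformal Killing field near some point. A Killing field on the connected manifold $\hat M$ which vanishes on an open set is zero, so these data lie in $\mathcal U$.
\end{proof}

\vspace{0.3cm}
\begin{thebibliography}{CBM01}

\bibitem[AM11]{AM} L. Andersson and V. Moncrief, \emph{Einstein spaces as attractors for the Einstein flow}, J. Differential Geom. 89 (2011).

\bibitem[And01]{And1} M. T. Anderson, \emph{On long-time evolution in general relativity and geometrization of 3-manifolds}, Comm. Math. Phys. 222 (2001).

\bibitem[And04]{And2} M. T. Anderson, \emph{Asymptotic behavior of future-complete cosmological space-times}, Classical Quantum Gravity 21 (2004).

\bibitem[BCS05]{BCS} R. Beig, P. T. Chru\'sciel and R. Schoen, \emph{KIDs are non-generic}, Ann. Henri Poincar\'e 6 (2005).

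\bibitem[Bur89]{Bur} G. A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989).

\bibitem[CB04]{CB} Y. Choquet-Bruhat, \emph{Future complete $U(1)$ symmetric Einsteinian spacetimes, the unpolarized case}, in: The Einstein equations and the large scale behavior of gravitational fields, Birkh\"auser, 2004.

\bibitem[CBG69]{CBG} Y. Choquet-Bruhat and R. Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. 14 (1969).

\bibitem[CBM01]{CBM} Y. Choquet-Bruhat and V. Moncrief, \emph{Future global in time Einsteinian spacetimes with $U(1)$ isometry group}, Ann. Henri Poincar\'e 2 (2001).

\bibitem[CFG92]{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem[CK93]{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

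\bibitem[CR70]{CR} P. E. Conner and F. Raymond, \emph{Actions of compact Lie groups on aspherical manifolds}, in: Topology of manifolds, Markham, 1970.

\bibitem[G\'er91]{Ger} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem[GMR90]{GMR} P. Ghanaat, M. Min-Oo and E. A. Ruh, \emph{Local structure of Riemannian manifolds}, Indiana Univ. Math. J. 39 (1990).

\bibitem[LF71]{Fer} J. Lelong-Ferrand, \emph{Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes}, Acad. Roy. Belg. Cl. Sci. M\'em. 39 (1971).

\bibitem[Lot18]{Lott} J. Lott, \emph{Collapsing in the Einstein flow}, Ann. Henri Poincar\'e 19 (2018).

\bibitem[Mon75]{Mon} V. Moncrief, \emph{Spacetime symmetries and linearization stability of the Einstein equations. I}, J. Math. Phys. 16 (1975).

\bibitem[MT80]{MT} J. E. Marsden and F. J. Tipler, \emph{Maximal hypersurfaces and foliations of constant mean curvature in general relativity}, Phys. Rep. 66 (1980).

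\bibitem[Rin06]{Rin1} H. Ringstr\"om, \emph{On curvature decay in expanding cosmological models}, Comm. Math. Phys. 264 (2006).

\bibitem[Rin15]{Rin2} H. Ringstr\"om, \emph{Instability of spatially homogeneous solutions in the class of $\mathbb{T}^2$-symmetric solutions to Einstein's vacuum equations}, Comm. Math. Phys. 334 (2015).

\bibitem[Tan03]{Tan} M. Tanimoto, \emph{Linear perturbations of spatially locally homogeneous spacetimes}, arXiv:gr-qc/0306087.

\bibitem[Tar90]{Tar} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem[TMY03]{TMY} M. Tanimoto, V. Moncrief and K. Yasuno, \emph{Perturbations of spatially closed Bianchi III spacetimes}, Classical Quantum Gravity 20 (2003).

\bibitem[WE97]{WE} J. Wainwright and G. F. R. Ellis (eds.), \emph{Dynamical systems in cosmology}, Cambridge University Press, 1997.

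\end{thebibliography}
\end{document}
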